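\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}_{\mathrm{opt}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{Bounded Factorization of Diffeomorphisms\\ into Optimal Mass Transport Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on a closed connected Riemannian manifold of dimension at least four, the number of optimal mass transport maps needed to factor a diffeomorphism isotopic to the identity is uniformly bounded if and only if the fundamental group is finite. In dimension three, finiteness is still necessary, and a bound exists on the sphere and on all lens spaces. In dimension two, a bound never exists. This answers a question of Abdelgalil and Georgiou in all dimensions $n\geq2$, except for $3$-manifolds with finite non-cyclic fundamental group. As a step in the proof, we show that every conjugation-invariant norm on the identity component of the diffeomorphism group of a closed $4$-manifold is bounded.
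\end{abstract}

\noindent\textbf{Keywords:} Optimal Mass Transport, Group of Diffeomorphisms, Bounded Generation.

\section{Introduction}

Let $\nu_1$ and $\nu_2$ be smooth positive probability measures on a closed connected Riemannian manifold $M$. The Optimal Mass Transport (OMT) problem asks for the cheapest map pushing $\nu_1$ to $\nu_2$, when moving $x$ to $y$ costs $c(x,y)=\frac12d(x,y)^2$. By McCann's theorem \cite{McCann}, the optimal maps are those of the form
\[
T=\exp^g(\grad\phi),\qquad \phi\ \text{$c$-convex}.
\]
A composition of such maps is usually not optimal. In particular, following OMT maps around a closed polygon of measures produces a measure-preserving map, the \emph{holonomy} of the polygon, which need not be the identity. For centered Gaussian measures, OMT maps are positive definite matrices, and Ballantine \cite{Ballantine} showed that five of them suffice to produce any real matrix of positive determinant.

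Abdelgalil and Georgiou initiated the nonlinear theory. In \cite{AG1} they proved that compositions of diffeomorphic OMT maps are dense in $\mathrm{Diff}_0(M)$, the identity component of the diffeomorphism group. In \cite{AG2} they proved that every element of $\mathrm{Diff}_0(M)$ is such a composition, with a uniform bound on the number of factors in a neighborhood of the identity. They left open whether a bound holds on the whole group, as it does in Ballantine's theorem. We show that the answer is governed by the topology of $M$ (see Theorems \ref{thm:yes} and \ref{thm:no} below):
\begin{quote}
Suppose that $\dim M\geq4$. There is an integer $k$ such that every element of $\mathrm{Diff}_0(M)$ is a composition of $k$ diffeomorphic OMT maps if and only if $\pi_1(M)$ is finite. If $\dim M=3$, such a $k$ exists when $\pi_1(M)$ is finite cyclic, and does not exist when $\pi_1(M)$ is infinite. If $\dim M=2$, it never exists.
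\end{quote}
No assumption is made on the metric. We do not decide the case of $3$-manifolds with finite non-cyclic fundamental group.

The positive part is the main one. Cutting an isotopy into small steps gives no bound, so we have to use OMT maps that are far from the identity. We first show that any diffeomorphism that changes a single coordinate in a fixed chart costs a bounded number of factors. We then fix one such diffeomorphism $\tau$ and bound the cost of all its conjugates $h\tau h^{-1}$. The support of a conjugate can be cut up and squeezed, at bounded cost, into arbitrarily thin tubes. It then remains to move a finite union of arcs, however long and tangled, into a standard position. This is where the dimension and the fundamental group enter. The proof ends with the boundedness of conjugation-invariant norms on $\mathrm{Diff}_0(M)$.

\subsection*{Note on bibliography}
The closest result is the local theorem of \cite{AG2}, which we use. The infinitesimal question, on Lie brackets of gradient fields, is treated in \cite{AG1,KMP}. Boundedness of conjugation-invariant norms is due to Burago, Ivanov and Polterovich \cite{BIP} for spheres and $3$-manifolds, and to Tsuboi \cite{Tsuboi1,Tsuboi2} in all dimensions other than two and four. For general $4$-manifolds it is, as far as we know, new (Proposition \ref{prop:four}). Our proof of it combines the treatment of graphs in those papers with the device of performing finger moves before Whitney moves \cite{Quinn}. These results do not by themselves bound the number of OMT factors, since OMT maps are not invariant under conjugation.

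Several other ideas are borrowed. The anisotropic scaling in Proposition \ref{prop:moves} is in the spirit of \cite{CGS}, and bounds such as Lemma \ref{lem:width} go back to \cite{SW}. The commutator identity \eqref{eq:BIP} is from \cite{BIP}, and Proposition \ref{prop:lens} adapts Alexander's braiding trick \cite{Alexander}. The two obstructions in Theorem \ref{thm:no} follow the use of the universal cover in \cite{MR} and of braiding in \cite{GG}.

\section{Preliminaries}

Throughout, $(M,g)$ is compact, connected, without boundary, and of dimension $n\geq2$. Maps are smooth unless stated otherwise. The group $G:=\mathrm{Diff}_0(M)$ carries the $C^\infty$-topology, products denote compositions, and $\e^X$ is the time-one flow of $X$. For an open set $W\subset M$, the subgroup $G_W$ consists of the endpoints of compactly supported isotopies of $W$ starting at the identity.

A function is $c$-convex if it is a supremum of functions of the form $\mathrm{const}-c(\cdot,y)$. As in \cite{AG1}, the diffeomorphic OMT maps are the elements of
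\[
\F:=\{\exp^g(\grad\phi)\mid \phi\in C^\infty(M)\text{ is $c$-convex}\}\cap G.
\]
A smooth $\phi$ is $c$-convex if and only if every $x$ minimizes $\phi+c(\cdot,Tx)$, where $T=\exp^g(\grad\phi)$. In that case $d(x,Tx)=|\grad\phi(x)|$ \cite{McCann}. The set $\F$ contains the identity and is closed under inversion, the potential of $T^{-1}$ being $-(\phi+\frac12|\grad\phi|^2)\circ T^{-1}$.

A \emph{conjugation-invariant norm} on a group is a real function that is symmetric, subadditive, constant on conjugacy classes, zero at the identity and positive elsewhere. We use the following results.
\begin{itemize}
\item[(F1)] There is an integer $k_0$ such that every element of some neighborhood of $\id$ in $G$ is a product of at most $k_0$ elements of $\F$ \cite[Theorem 1]{AG2}.
\item[(F2)] The group $G$ is simple \cite{Thurston}. If $n\neq2,4$, every conjugation-invariant norm on $G$ is bounded \cite{BIP,Tsuboi1,Tsuboi2}.
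\item[(F3)] Every conjugation-invariant norm on $G_W$ is bounded if $W$ is an open ball or a connected open $4$-dimensional $1$-handlebody. These are \emph{portable} manifolds, to which \cite[Theorem 1.17]{BIP} applies.
\end{itemize}
Let $\ell(f)$ be the least number of elements of $\F$ with product $f$. This \emph{length} is symmetric and subadditive, and it is finite by (F1). Also by (F1),
\begin{equation}\label{eq:limit}
f_j\to f\quad\Longrightarrow\quad \ell(f)\leq k_0+\sup\nolimits_j\ell(f_j).
\end{equation}
The letter $\Lambda$ always denotes a finite disjoint union of compact intervals. By isotopy extension, any sufficiently small perturbation of an embedding $\Lambda\to M$ is effected by a diffeomorphism of length at most $k_0$.

A \emph{cube} is an open set $U\subset M$ with coordinates that identify it with $(-1,1)^n$ and extend to a neighborhood of $\overline U$. A \emph{box} is a product of open intervals. A \emph{move in direction $i$}, of $\R^n$ or of a cube, is a compactly supported diffeomorphism that changes only the $i$-th coordinate. For example, $\e^{u\partial_i}$ is a move whenever $u$ has compact support. We write $|f|$ for the least number of moves of $\R^n$ with product $f$, and $\pi_i$ for the projection that forgets the $i$-th coordinate.

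The letter $C$ denotes a constant that may change from line to line. It depends only on $(M,g)$ and on charts fixed in advance, never on $\Lambda$ or on the diffeomorphisms and curves under discussion.

\section{Main Results}

\subsection*{Moves}
We begin with three elementary facts.

\begin{lemma}\label{lem:elem}
\begin{itemize}
\item[(a)] If $f$ has compact support and $\sup\|Df-I\|<1$, then $f$ is a product of $n$ moves supported in $\supp f$, one in each direction, taken in a fixed order. The move in direction $i$ is trivial if $f$ preserves $x_i$.
\item[(b)] An orientation-preserving affine map agrees on any given compact set with a product of $C$ moves. For every invertible affine map $A$, we have $|AfA^{-1}|\leq|f|+C$.
\item[(c)] Let $|f|\leq k$, let $Q$ be a box, and let $K\subset Q$ be compact with $f(K)\subset Q$. Then some product of $k$ moves supported in $Q$ agrees with $f$ on $K$, and equals $f$ if $\supp f\subset K$.
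\end{itemize}
\end{lemma}
\begin{proof}
(a) The maps $(f^1,\dots,f^i,x_{i+1},\dots,x_n)$ satisfy the same bound, so they are diffeomorphisms, and consecutive ones differ by a move.
(b) By Gaussian elimination, the map is a product of $C$ translations along the axes, shears, and positive dilations of one coordinate. Each is the flow of a multiple of some $\partial_i$, which we cut off. For the second claim, note also that coordinate reflections conjugate moves to moves.
(c) Conjugate by a coordinatewise diffeomorphism $Q\to\R^n$ that is the identity on $K\cup f(K)$.
\end{proof}

Products of $k$ moves supported in any number of disjoint boxes combine into a single product of $nk$ moves: insert identities so that the directions occur in the same order. We refer to this as working \emph{in parallel}. Apart from (F1), the next proposition is the only place where optimal transport enters the upper bound.

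\begin{proposition}\label{prop:moves}
For each cube $U$, the length $\ell$ is bounded on the moves of $U$.
\end{proposition}
\begin{proof}
By the disc theorem, any two cubes are related by an element of $G$, up to a coordinate reflection. So it suffices to treat $Q=(-\rho,\rho)^n$ in normal coordinates at a point $p$, where $\rho_1:=8n\rho$ is less than the injectivity radius. Let $B_R$ be the ball of radius $R$ about the origin. Let $E$ be the set of diffeomorphisms $\id+\nabla\phi$ of $\R^n$ with $\phi\in C_c^\infty(\R^n)$ and $I+\Hess\phi>0$.

\emph{Step 1: if $f$ is a product of $k$ elements of $E\cup E^{-1}$ and $\supp f\subset2Q$, then $\ell(f)\leq k+2+k_0$.}
For $\id+\nabla\phi\in E$ and small $\delta$, regard $\phi_\delta(x)=\delta^2\phi(x/\delta)$ as a function on $M$, and put $T_\delta=\exp^g(\grad\phi_\delta)$. The rescaled metrics converge to the Euclidean one, so $\delta^{-1}T_\delta(\delta\,\cdot)\to\id+\nabla\phi$ in $C^\infty$, with supports in $\supp\phi$. The same holds uniformly for $t\phi$, $0\leq t\leq1$, so $T_\delta\in G$. Moreover, $\Hess\phi_\delta\geq-(1-\eta)g$ for some $\eta>0$ and all small $\delta$. Hence $\phi_\delta+c(\cdot,T_\delta x)$, which is critical at $x$, is strictly convex on a ball about $T_\delta x$ of radius independent of $\delta$. Outside this ball it is larger than at $x$, because $\phi_\delta=O(\delta^2)$ and $d(x,T_\delta x)=O(\delta)$. Thus $T_\delta\in\F$.

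Next, let $\varrho$ be a diffeomorphism of $[0,\infty)$ that is linear near $0$ and is the identity on $[\rho_1,\infty)$. The radial map $Tx=\varrho(|x|)x/|x|$ has potential $\phi=\Phi(d(p,\cdot))$, where $\Phi'=\varrho-\id$. With $s=d(p,x)$ and $s'=d(p,x')$, the triangle inequality gives
\[
\phi(x')+c(x',Tx)\geq\Phi(s')+\tfrac12(s'-\varrho(s))^2,
\]
with equality at $x'=x$. The right side is minimal at $s'=s$, so $T\in\F$.

Now choose $R>\rho_1$ such that $B_R$ contains the supports of the $k$ potentials. Fix a radial diffeomorphism $b:\overline B_{\rho_1/2}\to\overline B_R$ that is the identity on $2Q$. For small $\delta$, the map $\delta b$ extends to a radial map $b_\delta\in\F$. If $f_\delta$ is the product of the corresponding maps $T_\delta^{\pm1}$, then $b_\delta^{-1}f_\delta b_\delta\to b^{-1}fb=f$, and \eqref{eq:limit} applies.

\emph{Step 2: moves of mean zero.}
Let $\sigma(x)=(x_1+u(x),x')$ be a move supported in $2Q$, and call $m(x')=\int u\,dx_1$ its mean. If $m=0$, then $u=\partial_1\Psi$ with $\Psi\in C_c^\infty(2Q)$. Put $A_\varepsilon=\mathrm{diag}(\varepsilon,1,\dots,1)$ and $\psi_\varepsilon=\varepsilon^2\Psi\circ A_\varepsilon^{-1}$. Since $1+\partial_1u>0$, we have $\id+\nabla\psi_\varepsilon\in E$ for small $\varepsilon$, and
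\[
A_\varepsilon^{-1}(\id+\nabla\psi_\varepsilon)A_\varepsilon=(x_1+u,\ x'+\varepsilon^2\nabla_{x'}\Psi)\longrightarrow\sigma .
\]
On $2Q$, the map $A_\varepsilon$ agrees with an element of $E$. Indeed, take $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $\phi=\frac12\chi(\eta\log|x|)\langle(A_\varepsilon-I)x,x\rangle$. Then $I+\Hess\phi=(1-\chi)I+\chi A_\varepsilon+O(\eta)$, which is positive for small $\eta$. Step 1 and \eqref{eq:limit} give $\ell(\sigma)\leq5+2k_0$.

\emph{Step 3: arbitrary moves.}
Let $\sigma$ be supported in $Q$, with mean $m$. Choose a move $\kappa_\varepsilon$ in direction $1$, supported in $2Q$, odd in $x_1$, and equal to $A_\varepsilon$ on $Q$. It has mean zero, and $\kappa_\varepsilon\sigma\kappa_\varepsilon^{-1}$ has mean $\varepsilon^2m$. Let $\mu_\varepsilon(x)=(x_1-\varepsilon^2m(x')\beta(x_1),x')$, where $\beta\in C_c^\infty((\rho,2\rho))$ has integral one. Then $\mu_\varepsilon\to\id$, and $\mu_\varepsilon\kappa_\varepsilon\sigma\kappa_\varepsilon^{-1}$ has mean zero. Step 2 and (F1) bound $\ell(\sigma)$. The other directions are treated in the same way.
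\end{proof}

The next two lemmas describe how moves act on curves, and how to shorten homotopies of curves.

\begin{lemma}\label{lem:coord}
Let $Q$ be a box in a cube, and let $\beta:\Lambda\to M$ be an embedding such that $\pi_i\beta$ is an injective immersion on $\beta^{-1}(\overline Q)$. Let $u\in C^\infty(\Lambda)$ be supported in $\beta^{-1}(Q)$, with $\beta+ue_i\in Q$ on $\supp u$. Then $\beta+ue_i=\sigma\beta$ for a move $\sigma$ supported in $Q$.
\end{lemma}
\begin{proof}
Choose a smooth $\tilde u$ on $\R^{n-1}$ with $\tilde u\circ\pi_i\beta=u$ on $\beta^{-1}(\overline Q)$. Choose $\zeta\in C_c^\infty(Q)$ equal to one on the segments from $\beta(t)$ to $\beta(t)+u(t)e_i$, for $t\in\supp u$. Let $\sigma$ be the time-one flow of $\zeta\cdot(\tilde u\circ\pi_i)\,\partial_i$.
\end{proof}

\begin{lemma}\label{lem:width}
Let $N$ be a closed connected Riemannian manifold with finite fundamental group, let $x_0\in N$, and let $\varepsilon>0$. There is an integer $m$ such that every map $\gamma:\Lambda\to N$, for every $\Lambda$, is joined to the constant map $x_0$ by maps $\gamma=\gamma_0,\dots,\gamma_m\equiv x_0$ with $\sup d(\gamma_i,\gamma_{i+1})<\varepsilon$.
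\end{lemma}
\begin{proof}
Lifting to the compact universal cover, we may assume that $N$ is simply connected. Fix a finite $\varepsilon/10$-net and a path from each net point to $x_0$. For every two net points, possibly equal, at distance less than $\varepsilon/2$, fix a shortest path between them and call it an edge. Each edge has a homotopy to $x_0$ in which its ends follow the fixed paths. These finitely many homotopies are equicontinuous, so there is $m'$ such that no point moves by more than $\varepsilon/2$ in time $1/m'$. On each interval, $\gamma$ is within $\varepsilon/2$ of a concatenation of edges. Run the homotopies of these edges side by side, sample at the multiples of $1/m'$, and smooth the resulting maps.
\end{proof}

\subsection*{Reduction to arcs}
Conjugation by an arbitrary diffeomorphism does no harm to a move that splits into small commuting pieces.

\begin{lemma}\label{lem:small}
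Let $U$ be a cube. For every $h\in G$ and every compact $K\subset U$ there is $\delta>0$ with the following property. If $X$ is a finite sum of commuting multiples of $\partial_i$, each supported in a subset of $K$ of diameter less than $\delta$, then $\ell(h\e^Xh^{-1})\leq C$. The constant does not depend on $h$, $K$ or $X$.
\end{lemma}
\begin{proof}
Fix finitely many cubes $U_\alpha$ and compact sets $K_\alpha\subset U_\alpha$ that cover $M$. For small $\eta$, consider in each $U_\alpha$ the boxes of side $2\eta$, centered on $\eta\Z^n$, that meet $K_\alpha\cap h(K)$. For each $\alpha$ they fall into $2^n$ families of disjoint boxes. On the preimage of such a box $Q$ we can write $h=Av$ in coordinates, with $A$ affine, $v$ compactly supported, and $\|Dv-I\|=O(\eta)$. To see this, let $A$ be a first-order Taylor polynomial of $h$ and cut off $A^{-1}h-\id$ at scale $\eta$. Fix $\eta$ so small that $\|Dv-I\|<1$ for all the boxes.

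Choose $\delta$ so that $h$ maps each subset of $K$ of diameter less than $\delta$ into one of the boxes. Grouping the summands accordingly gives a commuting product $\e^X=\prod_Q\e^{X_Q}$. The factor $h\e^{X_Q}h^{-1}=Av\e^{X_Q}v^{-1}A^{-1}$ is supported in $Q$. By Lemma \ref{lem:elem}, it is a product of $C$ moves supported in $Q$. Treat each family in parallel and apply Proposition \ref{prop:moves}.
\end{proof}

Write the coordinates of a cube $U$ as $(y,z)\in\R^{n-1}\times\R$. A \emph{comb} is a subset $\{y_1,\dots,y_m\}\times J$ of $U$, where $J$ is a compact interval.

\begin{lemma}\label{lem:germ}
Let $n\geq3$, and let $f\in G$ fix a comb pointwise. There is $s\in G$ with $\ell(s)\leq C$ such that, near each segment $\{y_j\}\times J$, the map $s^{-1}f$ is either the identity or the reflection in the hyperplane $y^1=y_j^1$.
\end{lemma}
\begin{proof}
Enclose the segments in disjoint boxes. By Lemma \ref{lem:elem}(c), and working in parallel, it suffices to consider one segment $\{0\}\times J$ in $\R^n$. Along it,
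\[
Df=\begin{pmatrix}B(z)&0\\ v(z)&1\end{pmatrix}.
\]
Composing with the reflection if necessary, we assume $\det B>0$. We must find $s$ with $|s|\leq C$ and the same germ as $f$ along the segment. If $Df=I$ there, cutting off $f-\id$ close to the segment gives a map to which Lemma \ref{lem:elem}(a) applies. So it suffices to \emph{realize} the matrix function $Df$, that is, to obtain it as the derivative of a product of $C$ moves that fixes the segment pointwise.

Let $E_{ab}$ be a matrix unit with $b<n$. The function $\exp(t(z)E_{ab})$ is realized by one move, the flow of a cutoff of $t(z)y^b\partial_a$. Products of boundedly many such functions give every $v$ with $B=I$, every upper triangular $B$ with positive diagonal, and every $B$ with values in a fixed neighborhood of $I$. By Gram--Schmidt, it remains to realize an arbitrary $B:J\to SO(n-1)$, with any $v$. If $n\geq4$, then $\pi_1SO(n-1)$ is finite, and Lemma \ref{lem:width} writes $B$ as a product of $C$ functions with values near $I$.

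If $n=3$, regard $y$ as a complex number. Given $\vartheta$ on $J$ with $\vartheta'>0$, the spiral $\gamma(z)=e^{(1+i)\vartheta(z)}$ is an embedded arc. Choose a real function $u$ on $\mathbb C$ with $u(\gamma(z))=-2z$ and $du_{\gamma(z)}(i\gamma'(z))=0$. Extend $\gamma$ to $\R$, and apply in turn the maps
\[
(y+\gamma(z),z),\qquad (y,z+u(y)),\qquad (y-\gamma(-z),z),\qquad(\bar y,-z).
\]
Each agrees on any compact set with a product of $C$ moves, and the composition fixes the segment. The first three maps act on the $y$-plane by $\xi\mapsto\xi+\gamma'du(\xi)=-(\gamma'/\bar\gamma')\bar\xi$. So the block $B$ of the composition is multiplication by $-\bar\gamma'/\gamma'=ie^{-2i\vartheta}$. This realizes every rotation whose angle has negative derivative, and any angle function is a difference of two such angles.
\end{proof}

\begin{proposition}\label{prop:reduce}
Let $n\geq3$, let $U$ be a cube, and let $\tau=\e^{a(y)b(z)\partial_z}$, where $a$ and $b$ have compact support. Let $h\in G$, and suppose that, on each comb in $U$, the map $h$ agrees with some diffeomorphism of length at most $k$. Then $\ell(h\tau h^{-1})\leq C(k+1)$, where $C$ does not depend on $h$, $a$ or $b$.
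\end{proposition}
\begin{proof}
Choose a closed box $K=K'\times J\subset U$ whose interior contains $\supp a\times\supp b$, and let $\delta$ be given by Lemma \ref{lem:small}. A partition of unity writes $a$ as a sum of $2^{n-1}$ functions, each supported in a finite union of disjoint boxes $Q_j\subset K'$ of diameter less than $\delta/2$. The corresponding flows commute. So we may assume that $a$ is one of these functions, and keep the same $K$ and $\delta$.

Let $y_j$ be the center of $Q_j$. Choose $\chi_j\in C_c^\infty(Q_j)$ equal to one on a concentric closed box containing $Q_j\cap\supp a$. Choose $\omega$ supported in $J$ and equal to one on $\supp b$. For $T>0$, define
\[
Y_i=-\omega(z)\sum_j\chi_j(y)(y^i-y_j^i)\,\partial_i,\qquad \kappa=\e^{TY_1}\cdots\e^{TY_{n-1}}.
\]
Splitting $\omega$ by a fine partition of unity writes $Y_i$ as a sum of fields with supports of diameter less than $\delta$. They commute, because $z$ is constant along each of them. Lemma \ref{lem:small} therefore gives $\ell(h\kappa h^{-1})\leq C$ for \emph{every} $T$.

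On the part of $\supp\tau$ over $Q_j$, the map $\kappa$ is $(y,z)\mapsto(y_j+e^{-T}(y-y_j),z)$. Hence $\tau'=\kappa\tau\kappa^{-1}$ is a move in the $z$-direction, and its support approaches the comb $\{y_j\}_j\times J$ as $T\to\infty$. By the hypothesis and Lemma \ref{lem:germ}, there is $s$, independent of $T$, with $\ell(s)\leq k+C$ and such that $s^{-1}h$ is the identity or a reflection near each segment of this comb. For large $T$ we get $h\tau'h^{-1}=s\tau''s^{-1}$, where the move $\tau''$ is obtained by reflecting some of the pieces of $\tau'$. Thus
\[
h\tau h^{-1}=(h\kappa h^{-1})^{-1}\,s\tau''s^{-1}\,(h\kappa h^{-1}),
\]
and Proposition \ref{prop:moves} completes the proof.
\end{proof}

\subsection*{Moving arcs}
In dimension at least four, the hypothesis of Proposition \ref{prop:reduce} follows from general position.

\begin{proposition}\label{prop:arcs}
Let $n\geq4$ and let $\pi_1(M)$ be finite. For any two embeddings $\gamma_0,\gamma_1:\Lambda\to M$ there is $s\in G$ with $s\gamma_0=\gamma_1$ and $\ell(s)\leq C$.
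\end{proposition}
\begin{proof}
Let $\mathcal O_k$ be the closure of $\{s\gamma_0\mid\ell(s)\leq k\}$ in $C^\infty(\Lambda,M)$. Its elements need not be embeddings. Fix finitely many cubes $U_\alpha$ and a subordinate partition of unity $\rho_\alpha$. Fix $\varepsilon$, less than the injectivity radius, such that $U_\alpha$ contains the $\varepsilon$-neighborhood of $\supp\rho_\alpha$.

Call $\gamma'=\gamma+ue_i$ an \emph{elementary modification} of $\gamma$ if, for some $\alpha$, both maps send $\supp u$ into $U_\alpha$, in whose coordinates the sum is taken. If $\gamma\in\mathcal O_k$, then $\gamma'\in\mathcal O_{k+C}$. Indeed, approximate $\gamma$ by an embedding $\beta=s\gamma_0$ with $\ell(s)\leq k$. Since $n-1\geq3$, an arbitrarily small perturbation, which costs at most $k_0$, makes $\pi_i\beta$ an injective immersion on $\beta^{-1}(\overline U_\alpha)$. By Lemma \ref{lem:coord}, one move then takes $\beta$ to $\beta+ue_i$, which approximates $\gamma'$.

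Two maps at uniform distance less than $\varepsilon$ are joined by $C$ elementary modifications. To see this, write $\gamma'=\exp_\gamma v$ and pass through the maps $\exp_\gamma\bigl(\sum_{\alpha'\leq\alpha}(\rho_{\alpha'}\circ\gamma)\,v\bigr)$. Consecutive ones differ only on $\gamma^{-1}(\supp\rho_\alpha)$, where both lie in $U_\alpha$, and there we change one coordinate at a time.

Lemma \ref{lem:width} joins $\gamma_0$ to $\gamma_1$, through a constant map, in $C$ steps of size less than $\varepsilon$. Hence $\gamma_1\in\mathcal O_C$. Since $\gamma_1$ is an embedding, a last small perturbation finishes the proof.
\end{proof}

In dimension three, arcs cannot pass through each other. We use instead isotopies that preserve a coordinate, which can braid arcs in an arbitrary way.

\begin{lemma}\label{lem:level}
Let $n=3$ and let $U$ be a cube.
\begin{itemize}
\item[(a)] Two embeddings $\Lambda\to U$ with the same locally constant third coordinate are related by four moves.
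\item[(b)] The length $\ell$ is bounded on the endpoints of compactly supported isotopies of $U$ that preserve $x_3$.
\item[(c)] Let $\mathbb C\times S^1\subset M$ be an open solid torus with coordinates $(w,z)$. The length $\ell$ is bounded on the endpoints of compactly supported isotopies of $\{|w|<4\}$ that preserve $z$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Enclose the finitely many levels in slabs with disjoint closures. Choose an embedding $\zeta:\Lambda\to(-1,1)$ that sends each component to the range of heights of its slab. Lemma \ref{lem:coord}, applied in all the slabs at once, replaces the third coordinate of either embedding by $\zeta$ in one move. Since $\zeta$ is an embedding, two further applications match the first two coordinates.

(b) Write the endpoint as $f=f_N\cdots f_1$, where the $f_i$ preserve $x_3$, are supported in a compact set $K\subset U$, and satisfy $\|Df_i-I\|<1$. By Lemma \ref{lem:elem}(a), each $f_i$ is a product of two moves, in directions $1$ and $2$. Working in $\R^3$, let $\tau=\e^{a(x_2,x_3)b(x_1)\partial_1}$ be a move that is the translation by $2e_1$ on a box containing $K+2ie_1$ for $0\leq i\leq N+1$. Put $\psi=\prod_{i=1}^N\tau^i(f_i\cdots f_1)\tau^{-i}$. The sets $\tau^i(K)$ are disjoint, so
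\begin{equation}\label{eq:BIP}
(\psi\tau\psi^{-1})\,\tau^{-1}=\Bigl(\prod_{i=1}^N\tau^if_i\tau^{-i}\Bigr)\,\tau^{N+1}f^{-1}\tau^{-N-1}.
\end{equation}
The product in large parentheses consists of two moves, and $\tau^{N+1}$ is one move. Transplant \eqref{eq:BIP} to $U$ by a coordinatewise diffeomorphism that is the identity on $K$. This leaves $f$ unchanged and preserves the form of $\tau$. Since $\psi$ preserves $x_3$, part (a) shows that it agrees with a product of four moves on any comb parallel to $e_1$. Proposition \ref{prop:reduce} bounds $\ell(\psi\tau\psi^{-1})$, and \eqref{eq:BIP} then bounds $\ell(f)$.

(c) Fix $\lambda:S^1\to[0,1]$ equal to $0$ on one open arc and to $1$ on another. Given the isotopy $f_t$, put $f'_t(w,z)=f_{t\lambda(z)}(w,z)$. Then $f'_t$ and $(f_t')^{-1}f_t$ preserve $z$ and are supported in two fixed cubes, so (b) applies.
\end{proof}

\begin{proposition}\label{prop:lens}
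The conclusion of Proposition \ref{prop:arcs} also holds if $n=3$ and $\pi_1(M)$ is finite cyclic.
\end{proposition}
\begin{proof}
By Perelman's theorem \cite{MT}, $M$ is $S^3$ or a lens space. So it is the union of two copies of $\mathbb C\times\R/2\pi\Z$, with coordinates $(w,z)$ and $(w',\Theta)$, each being the complement of the core of the other. Writing $w=re^{i\theta}$, we have on the overlap
\[
|w'|=1/r,\qquad\Theta=p\theta+qz,
\]
for integers $p\geq1$ and $q$. Call an isotopy \emph{admissible} if it is compactly supported in $\{r<4\}$ and preserves $z$, or is compactly supported in $\{|w'|<4\}$ and preserves $\Theta$. Its endpoint has bounded length by Lemma \ref{lem:level}(c). An isotopy of arcs within one of these two solid tori that does not change the circle coordinate extends to an admissible isotopy: extend its velocity tangentially to the discs.

Choose distinct values $z_j$ in a fixed short arc of the circle, one for each component of $\Lambda$. We move an arbitrary embedding $\gamma$, by boundedly many admissible isotopies and small perturbations, until its $j$-th component lies in the disc $\{r<4,\ z=z_j\}$. Lemma \ref{lem:level}(a) then completes the proof. Below, $r,\theta,z,\Theta$ are evaluated along the current curve, and a dot denotes the derivative in its parameter.

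\emph{Step 1: preparation.}
Perturb $\gamma$ off both cores. Two admissible radial isotopies bring it into $\{2<r<3\}$. Perturb it so that $z$ has finitely many critical points, all nondegenerate and none at an endpoint. The tangent at a critical point lies in a level of $z$. Rotating the levels in small balls about these points, we arrange that $\dot\Theta>0$ there.

Perturb again so that the projection $(\theta,z)$ has finitely many double points and no triple points. We may assume that the $z$-levels of the double points and of the endpoints are distinct and non-critical. A rotation $\theta\mapsto\theta+\alpha(z)$, cut off near $r=4$, adds $p\alpha'(z)\dot z$ to $\dot\Theta$ and creates no new double points. Choose $\alpha'$ at those levels so that $\dot\Theta>0$ at each endpoint and, at each double point, on the strand with larger $r$.

Wherever $\dot\Theta\leq0$, we now have $\dot z\neq0$, and the radial segment from $\gamma(t)$ to the core $r=0$ meets the curve only at $\gamma(t)$. These two conditions persist on a finite union $Z$ of compact intervals, interior to $\Lambda$, whose interior contains $\{\dot\Theta\leq0\}$. For $t\in Z$, consider the star-shaped region
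\[
\Omega_t(\varepsilon)=\{r<3/2\}\cup\{r<r(t)+\varepsilon,\ |\theta-\theta(t)|<\varepsilon\}
\]
in the disc $z=z(t)$. By compactness, and since $z$ is injective near each point of $Z$, there is a small $\varepsilon>0$ such that $\Omega_t(\varepsilon)$ contains no $\gamma(t')$ with $t'\neq t$. In particular, if $t\neq t'$ in $Z$ lie on the same level, their angles differ by at least $\varepsilon$. So $\Omega_t(\varepsilon/2)$ and $\Omega_{t'}(\varepsilon/2)$ meet only in $\{r<3/2\}$.

\emph{Step 2: making $\Theta$ increase.}
Choose a fine finite set of points in the interior of $Z$ with distinct $z$-values. Surround them by very short intervals $J_i$ whose $z$-images are disjoint. Replace $\theta$ on $Z$ by a sawtooth function $\theta_1$, equal to $\theta$ near $\partial Z$, such that $|\theta_1-\theta|<\varepsilon/4$ and $p\dot\theta_1+q\dot z>0$ outside the interiors of the $J_i$. The linear interpolation from $\theta$ to $\theta_1$ keeps $\gamma(t)$ in $\Omega_t(\varepsilon/2)$ and in $\{r>2\}$, so it is an isotopy.

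On each $J_i$, keep $z$ and replace $w$ by a path that goes in almost radially to $r=4/3$, turns almost once in the positive direction, and comes back out. As $J_i$ is very short, this can be done within $\Omega_t(\varepsilon/2)$, with $\dot\Theta>0$ and with no change near $\partial J_i$. The regions are star-shaped, so the old and new paths are homotopic within them, relative to the ends. At each level at most one strand enters $\{r<3/2\}$, so these homotopies together form an isotopy that preserves $z$. The new curve lies in $\{r>5/4\}$ and has $\dot\Theta>0$ everywhere.

\emph{Step 3: sliding.}
Parametrize the $j$-th component by a lift $t\in[a_j,b_j]$ of $\Theta$. Prolong it in $\{r>1\}$, keeping $\Theta$ as the parameter, first by a connecting arc and then by a long embedded spiral in the annulus $\{1<r<5/4,\ z=z_j\}$. Call the result $\hat\gamma_j$. Choose $S\in2\pi\mathbb N$, and make the spirals long enough, so that $\hat\gamma_j([a_j+S,b_j+S])$ lies in the spiral for every $j$. By general position, the prolonged curves may be taken embedded and disjoint. With $R_s(w',\Theta)=(w',\Theta+s)$, the family
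\[
t\longmapsto R_{-s}\,\hat\gamma_j(t+s),\qquad t\in[a_j,b_j],\quad 0\leq s\leq S,
\]
is an isotopy in $\{|w'|<1\}$ that does not change $\Theta$. Since $R_{-S}=\id$, it ends with the $j$-th component in the disc $z=z_j$.
\end{proof}

\subsection*{Four-manifolds}
The next result supplies the case of (F2) that we still need. It does not involve the metric or the fundamental group.

\begin{proposition}\label{prop:four}
If $n=4$, every conjugation-invariant norm $\nu$ on $G$ is bounded.
\end{proposition}
\begin{proof}
A compact subset of a finite disjoint union $W$ of open balls can be moved into a fixed ball. So, by (F3), $\nu$ is bounded on all such $G_W$ by one constant. By the fragmentation lemma it is also bounded near $\id$, and we may perturb freely.

Take a self-indexing Morse function with a gradient that is standard near the critical points. Let $P_-$ be the graph formed by the descending manifolds of the points of index $0$ and $1$. Let $P_+$ be the graph formed by the ascending manifolds of the points of index $3$ and $4$. Let $D_-$ and $D_+$ be the unions of the descending and ascending discs of the points of index $2$. They are properly embedded and transverse in $X=M\setminus(P_-\cup P_+)$. The sets $W_\pm=M\setminus(P_\pm\cup D_\pm)$ are connected open $1$-handlebodies, so $\nu$ is bounded on $G_{W_\pm}$.

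\emph{Step 1: reduction to $G_X$.}
Let $f_t$ be an isotopy from $\id$ to $f$. Put $\Gamma=P_-\cup P_+$, $F(x,t)=f_t(x)$, and $\Pi=F(\Gamma\times[0,1])$. Replace $f_t$ by $\tilde f_0^{-1}\tilde f_t$ for a generic small perturbation $\tilde f_t$. Then $F$ is an immersion on the product of each edge with $[0,1]$, and has at most countably many double points on $\Gamma\times[0,1]$. So, for all but countably many $x\in\Gamma$, the set $\Pi$ is a single embedded band near the curve $F(\{x\}\times[0,1])$.

For a generic small $u\in G$, the set $u(P_+\cup D_+)$ meets $\Pi$ in finitely many points, each on such a curve and with $t>0$. Pushing these bands along themselves towards $t=0$ gives $v\in G$ such that $v(\Pi)\subset\Pi$ misses those points. Hence $\Pi$ lies in $W'=v^{-1}u(W_+)$. Cutting off the velocity field of $f_t$ gives an isotopy $f'_t$, compactly supported in $W'$, that agrees with $f_t$ near $\Gamma$. Then $f_1'$ is conjugate into $G_{W_+}$, and $(f'_1)^{-1}f\in G_X$. It remains to bound $\nu$ on $G_X$.

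\emph{Step 2: double cosets.}
Let $H_\pm$ be the group of endpoints of compactly supported isotopies of $X$ that preserve $D_\pm$. Cut off such an isotopy inside a tubular neighborhood of $D_\pm$, which is a disjoint union of balls. The remaining factor lies in $G_{W_\pm}$. Thus $\nu$ is bounded on $H_+$ and $H_-$.

Let $\mathcal T$ be the set of $f\in G_X$ such that $f(D_-)$ is transverse to $D_+$, and write $[f]=H_+fH_-$. A \emph{graph chart} for $f\in\mathcal T$ is a chart in $X$, with image $\R^4$, in which
\[
D_+=\{x_3=x_4=0\},\qquad f(D_-)=\{x_2=0,\ x_4=b(x_1,x_3)\}
\]
for some function $b$. It is a \emph{finger chart} if $b\equiv1$. A \emph{finger system} for $f$ is a product $\Phi$ of moves in direction $4$, supported in finitely many disjoint finger charts, such that $\Phi f\in\mathcal T$. These charts are then graph charts for $\Phi f$. We write $[f]\to[\Phi f]$. If $a\in H_+$ and $a'\in H_-$, then $a\Phi a^{-1}$ is a finger system for $afa'$ with the same target. So an arrow can be realized from any representative.

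A generic isotopy in $G_X$ leaves $\mathcal T$ at finitely many times. At each of them, $f_t(D_-)$ has one quadratic tangency with $D_+$, modeled on $\{x_2=0,\ x_4=x_1^2\pm(t-t_0)\}$. These are the usual finger and Whitney moves \cite[Chapter 1]{FQ}. On the side with no intersection points, dividing $x_4$ by $x_1^2+|t-t_0|$ and reparametrizing a box gives a finger chart. By isotopy extension, $[f_t]$ is constant between these times, and changes across each of them by an arrow or a reversed arrow. Hence every class $[f]$ is joined to $[\id]$ by a zigzag of arrows.

\emph{Step 3: finger systems can be made disjoint.}
Let $K$ be a compact subset of a finite disjoint union of graph charts for $f$, and let $\Phi$ be a finger system for $f$. We claim that $\Phi$ can be replaced, without changing $[\Phi f]$, by a system whose charts avoid $K$.

Shrink the charts of $\Phi$ to boxes with compact closure $K'$ in the original charts. The fields
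\[
-x_2\partial_2-x_3\partial_3-x_3\frac{\partial b}{\partial x_3}\partial_4\quad\text{in a graph chart},\qquad -x_1\partial_1-x_2\partial_2-x_3\partial_3\quad\text{in a finger chart},
\]
are tangent to both $D_+$ and $f(D_-)$. After cutting off, the flow of the first pushes $K$ into any neighborhood of a compact part $\Delta$ of the planes $\{x_2=x_3=0\}$. The flow of the second pushes $K'$ into any neighborhood of a compact part $L$ of the $x_4$-axes. Now $L$ meets each of the two surfaces in finitely many points, none of them on both, while $\Delta$ meets each in curves. A small isotopy preserving both surfaces first moves these points off $\Delta$. It then moves the rest of $L$ off $\Delta$, since $1+2<4$.

Combining the three isotopies gives $u$, isotopic to $\id$ through maps preserving both surfaces, with $u(K')\cap K=\emptyset$. As $u\in H_+$ and $f^{-1}uf\in H_-$, the system $u\Phi u^{-1}$ proves the claim.

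\emph{Step 4: conclusion.}
If $\Phi$ and $\Phi'$ are systems for $f$, Step 3 lets us assume that their charts are disjoint. Then $[\Phi f]\to[\Phi\Phi'f]\leftarrow[\Phi'f]$. If instead $\Phi'$ is a system for $\Phi f$, Step 3 applied to $\Phi f$ again makes the charts disjoint. Then $\Phi'\Phi$ is a single system for $f$. So the relation $\to$ is confluent and transitive. By induction on the length of a zigzag, $[\id]$ and $[f]$ have a common target. That is,
\[
f\in\Psi^{-1}H_+\Phi H_-
\]
for finger systems $\Phi$ and $\Psi$. Each of these lies in $G_W$ for a disjoint union of balls $W$, so $\nu(f)$ is bounded.
\end{proof}

\subsection*{The factorization theorems}
We can now prove the positive part of the statement in the introduction.

\begin{theorem}\label{thm:yes}
Suppose that $n\geq4$ and $\pi_1(M)$ is finite, or that $n=3$ and $\pi_1(M)$ is finite cyclic (possibly trivial). Then there is $k=k(M,g)$ such that every element of $\mathrm{Diff}_0(M)$ is a composition of $k$ diffeomorphic OMT maps.
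\end{theorem}
\begin{proof}
Define $\nu(f)=\sup_{h\in G}\ell(hfh^{-1})\in[0,\infty]$. Fix a cube and a map $\tau\neq\id$ as in Proposition \ref{prop:reduce}. For any $h\in G$ and any comb, apply Proposition \ref{prop:arcs} or \ref{prop:lens} to the inclusion of the comb and to its composition with $h$. This verifies the hypothesis of Proposition \ref{prop:reduce} with a constant independent of $h$, so $\nu(\tau)<\infty$.

The set where $\nu$ is finite is thus a non-trivial normal subgroup, and it is all of $G$ by simplicity. Hence $\nu$ is a conjugation-invariant norm. It is bounded by (F2) or Proposition \ref{prop:four}. Finally, $\ell\leq\nu$ and $\id\in\F$.
\end{proof}

Taking the successive images of a measure under the $k$ factors gives the following.

\begin{corollary}
In the setting of Theorem \ref{thm:yes}, every element of $\mathrm{Diff}_0(M)$ that preserves a smooth positive probability measure is the holonomy of a closed polygon of $k$ such measures, based at the given one.
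\end{corollary}

\begin{remark}
Unlike Ballantine's constant, $k$ must grow with the dimension: $k\geq n$. Indeed, the $j$-jet at a given point of a composition of $k$ elements of $\F$ is a smooth function of the $(j+1)$-jets of the $k$ potentials at the successive images of that point. These involve $k\binom{n+j+1}{n}$ parameters, whereas the $j$-jets of elements of $G$ fill an open set of dimension $n\binom{n+j}{n}$. Apply Sard's theorem and let $j\to\infty$.
\end{remark}

It remains to prove the negative part.

\begin{theorem}\label{thm:no}
If $\pi_1(M)$ is infinite, or if $n=2$, then $\ell$ is unbounded on $\mathrm{Diff}_0(M)$.
\end{theorem}
\begin{proof}
Let $\widetilde M$ be the universal cover. For $T=\exp^g(\grad\phi)\in\F$, put $T_t=\exp^g(t\grad\phi)$, $0\leq t\leq1$. Along this homotopy, points follow geodesics with speed at most $\diam M$. So a product of $k$ elements of $\F$ has a lift to $\widetilde M$ that moves each point by at most $k\diam M$.

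Suppose that $\pi_1(M)$ is infinite, and fix $\tilde p,\tilde q\in\widetilde M$ over distinct points $p,q$. Since $n\geq2$, for each $N$ there is an isotopy that fixes $p$ and drags $q$ along a path whose lift from $\tilde q$ ends at distance more than $N$ from $\tilde p$. Let $f$ be its endpoint. Any two lifts of $f$ differ by an isometry, so
\[
N<d(\tilde p,\tilde q)+2\,\ell(f)\diam M .
\]

The remaining manifolds are $S^2$ and $\R P^2$. We first recall why $T_t$ is injective. Suppose that $T_tx=T_tx'$ with $0<t<1$, and put $a=d(x,Tx)$ and $a'=d(x',Tx')$. The minimizing property of $\phi$ and the triangle inequality give
\[
a^2+a'^2\leq d(x,Tx')^2+d(x',Tx)^2\leq a^2+a'^2-2t(1-t)(a-a')^2 .
\]
So $a=a'$ and the broken geodesics through $T_tx$ are minimizing, which forces $x=x'$. Thus $T_t$ lifts to an isotopy of homeomorphisms of $\widetilde M$.

Identify $\widetilde M$ with the Riemann sphere by a diffeomorphism. For four distinct points moving under an isotopy, let $\mathcal W$ be the total change in the argument of the cross-ratio
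\[
\frac{(z_1-z_2)(z_3-z_4)}{(z_1-z_3)(z_2-z_4)} .
\]
We claim that $|\mathcal W|\leq C$ along $T_t$. Divide $[0,1]$ into intervals of a small length $\delta$ that depends only on the metric. On each interval, after a rotation of the Riemann sphere, the four points stay in a fixed disc of $\mathbb C$. By the geodesic equation and the bound on the speeds, each difference $u=z_i-z_j$ satisfies $|\ddot u|\leq C(|u|+|\dot u|)$. By Gronwall's inequality, for small $\delta$ the vector $(u,\dot u)$ changes by at most half its initial norm. Hence either $u$ or $\dot u$ stays in an open half-plane bounded by a line through the origin. In both cases $u$ crosses that line at most once, so its argument changes by at most $2\pi$. The claim follows.

For a loop of homeomorphisms, $\mathcal W$ is a continuous $2\pi\Z$-valued function on the connected space of ordered quadruples, and is therefore constant. Exchanging $z_2$ and $z_3$ inverts the cross-ratio, so this constant is zero. Two isotopies of $M$ from $\id$ to $f$ lift to isotopies with the same endpoint, since the non-trivial deck transformation, if there is one, reverses orientation. Consequently $\mathcal W$ depends only on $f$ and the four points, and $|\mathcal W|\leq C\ell(f)$.

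Finally, let $f$ be the endpoint of an isotopy, supported in a small disc, that rotates a smaller concentric disc through $N$ full turns. Take $z_1$ at the center of a lift of the smaller disc, $z_2$ elsewhere in that lift, and $z_3,z_4$ outside the lifts of the larger disc. Then $|\mathcal W|=2\pi N$, so $\ell(f)\geq2\pi N/C$.
\end{proof}

\section{Concluding Remarks}
We have determined when Ballantine's uniform bound survives in the smooth setting, for all closed manifolds of dimension at least two other than the three-dimensional spherical space forms with non-cyclic fundamental group. For those, such as the Poincar\'e sphere, the proof of Theorem \ref{thm:yes} shows that the problem is exactly whether the conclusion of Proposition \ref{prop:arcs} holds. Our argument for lens spaces uses their decomposition into two solid tori and does not extend. We have not tried to optimize $k$, and we have not treated the second version of the problem in \cite{AG1}, where the factors are flows of gradient fields.

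After Proposition \ref{prop:moves}, the upper bound uses only that $\ell$ is a word length that is bounded near the identity and on the moves of each cube. The fragmentation length with respect to a \emph{fixed} open cover of $M$ has these properties, so it too is bounded on $\mathrm{Diff}_0(M)$ under the hypotheses of Theorem \ref{thm:yes}. The corresponding question for homeomorphism groups of manifolds with finite fundamental group is discussed in \cite{MR,Rosendal}, and the same method may be of use there.

\end{document}
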